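\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\mol}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[1]{\medbreak\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Knot types of quasicircles]
{Knot types of quasicircles and zeros of the Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a tame Jordan curve in $\R^3$ in which any two points $x,y$ are joined
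by a subarc of diameter at most $D\abs{x-y}$, we prove that its Alexander
polynomial satisfies
\[
 \Delta(e^z)\ne0\qquad\text{whenever } \abs z\le cD^{-7},
\]
where $c>0$ is an absolute constant, and that the exponent $7$ is optimal.
The curve need not be rectifiable. Hence there is no $D$ for which every knot
type contains a $D$-quasicircle, and the quasiconformal form of Gromov's
question on the distortion of knots has a negative answer. We also show that
quasicircles with a fixed constant realize knot types of arbitrarily large
distortion. The main estimate comes from a construction, scale by scale, of
vector potentials in the complement of the curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Distortion of knots}
The \emph{distortion} of a rectifiable Jordan curve $\gamma\subset\R^3$ is the
smallest number $\delta$ such that any two points $x,y\in\gamma$ are joined by
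a subarc of \emph{length} at most $\delta\abs{x-y}$. Gromov asked whether all
knot types can be realized with a universal bound on the distortion
\cite[p.~114]{Gromov}. The question is delicate because the distortion is
invariant under scaling. Knots can be tied at smaller and smaller scales, so
that one bound accommodates infinitely many knot types.

The answer is negative. Pardon proved that the torus knot $T_{p,q}$ has
distortion at least $\min(p,q)/160$ \cite{Pardon}, and Gromov and Guth obtained
other examples from branched covers by hyperbolic manifolds \cite{GromovGuth}.
Further lower bounds are known in terms of bridge number and bridge distance
\cite{BCTT}, and for connected sums with $T_{p,p+1}$ \cite{Vasudevan}.
The arguments of Pardon and of Gromov and Guth start from the same fact: the
length of $\gamma$ in a ball of radius $r$ is of order at most $\delta r$, so
that many spheres and planes meet $\gamma$ in few points.

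\subsection{Knotted quasicircles}
In quasiconformal geometry, length is replaced by diameter. A Jordan curve
$\gamma\subset\R^3$ is a \emph{$D$-quasicircle} when any two points
$x,y\in\gamma$ are joined by a subarc $I$ such that
\begin{equation}\label{eqTurning}
 \diam I\le D\abs{x-y}.
\end{equation}
This is the bounded turning condition of Ahlfors \cite{Ahlfors}. By a theorem of
Tukia and V\"ais\"al\"a, it characterizes quantitatively the images of the circle
under quasisymmetric embeddings \cite{TukiaVaisala}. Knotted quasicircles occur,
for instance, as limit sets of surface groups acting on hyperbolic four-space
\cite{GLT}.

Gromov's question then takes the following form: \emph{is there a constant $D$
such that every knot type is represented by a $D$-quasicircle?}
A curve of distortion $\delta$ is a $\delta$-quasicircle. On the other hand,
a quasicircle can have Hausdorff dimension close to $3$, and counting its
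intersections with spheres gives no information. We know of no earlier lower
bound for $D$ that tends to infinity along a sequence of knot types.

We answer this question by an estimate on the Alexander polynomial. A Jordan
curve is \emph{tame} when some homeomorphism of $\R^3$ maps it to a smooth knot;
we write $\Delta_\gamma$ for the Alexander polynomial of that knot.

\begin{theorem}\label{theoremMain}
There exists $c>0$ such that if $\gamma\subset\R^3$ is a tame $D$-quasicircle,
$z\in\C$ and $\Delta_\gamma(e^z)=0$, then
\[
 \abs z\ge cD^{-7}.
\]
\end{theorem}

Tameness is a purely topological assumption here. Nothing is required of the
homeomorphism, and $\gamma$ may have infinite length.

\begin{theorem}\label{theoremTorus}
There exists $c>0$ with the following property. Let $p,q\ge2$ be coprime. If a
tame $D$-quasicircle represents $T_{p,q}$, a connected sum of $T_{p,q}$ with any
knot, or a knot concordant to $T_{p,q}$, then
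\[
 D\ge c\,(pq)^{1/7}.
\]
In particular, for every $D$ some knot type, and even some concordance class,
contains no $D$-quasicircle.
\end{theorem}

The same lower bound holds a fortiori for the distortion. It tends to infinity
also for the knots $T_{2,q}$, where the bound of \cite{Pardon} does not. We do
not know the best exponent for torus knots. For theorem~\ref{theoremMain}, the
exponent cannot be improved.

\begin{theorem}\label{theoremSharp}
There exists $C>0$ such that for every $D\ge C$ there are a piecewise smooth
$D$-quasicircle $\gamma$ and $z\in\C$ with $\Delta_\gamma(e^z)=0$ and
$\abs z\le CD^{-7}$.
\end{theorem}

The number $7$ is $2+2+3$. About $D^2$ strands of a $D$-quasicircle can cross a
ball, two such bundles can have linking number $D^2\cdot D^2$, and two distant
parts of the curve can meet in this way in about $D^3$ places.

Finally, the unboundedness in theorem~\ref{theoremTorus} cannot be deduced from
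the unboundedness of the distortion, even by changing the representative of the
knot.

\begin{theorem}\label{theoremDistortion}
There exist $D$, $c>0$ and polygonal $D$-quasicircles $\gamma_1,\gamma_2,\dotsc$
such that every smooth curve isotopic to $\gamma_j$ has distortion at least
$c\,2^j$.
\end{theorem}

To prove theorem~\ref{theoremMain}, we use the classical description of the
zeros of $\Delta_\gamma$ by twisted cohomology \cite{Burde,deRham}. A zero $e^z$
gives a nontrivial solution of
\[
 \curl\omega+zA\times\omega=0\qquad\text{in }\R^3\setminus\gamma,
\]
where the field $A$ computes the linking number with $\gamma$
(\S\ref{sectionTwisted}). From polygons inscribed in $\gamma$ at all dyadic
scales we construct such a field with $\abs A\le CD^2/\dist(\cdot,\gamma)$
(\S\ref{sectionPolygons}). Telescoping sums of polygons are a standard way of
integrating on fractal curves, see \cite{HarrisonNorton}.

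The main new ingredient is proposition~\ref{propositionPotential}. It inverts the
curl in a weighted uniform norm at the cost of a factor $D^5$, \emph{up to the
product of $A$ by a function}. That term is not small, but it disappears from the
product $A\times\omega$. When $\abs zD^7$ is small, we can thus make
$A\times\omega$ tend to zero within a cohomology class, which forces the class to
vanish (\S\ref{sectionMainProof}). The examples of theorems~\ref{theoremSharp}
and~\ref{theoremDistortion} are built in \S\ref{sectionSharp} and
\S\ref{sectionDistortion}.

The letters $C$ and $c$ denote positive absolute constants, which may change from
line to line. Some lemmas contain a parameter $\lambda\ge1$, on which their
constants may depend. They are only applied with absolute values of $\lambda$.

\section{Twisted cohomology and level surfaces}\label{sectionTwisted}

Let $\gamma$ be a tame Jordan curve, with an orientation, and let
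\[
 \Omega=\R^3\setminus\gamma,\qquad d=\dist(\cdot,\gamma).
\]
Functions and vector fields on $\Omega$ or on $\R^3$ are smooth and complex
valued unless otherwise stated. A \emph{linking field} is a real vector field $A$
on $\Omega$ whose circulation along every loop is the linking number of that loop
with $\gamma$. Since the linking number identifies $H_1(\Omega)$ with $\Z$, every
curl-free field on $\Omega$ has the form $\kappa A+\nabla v$ with $\kappa\in\C$.

Fix a linking field $A$ and $z\in\C$. We call a field $\omega$ \emph{$z$-closed}
if $\curl\omega+zA\times\omega=0$, and \emph{$z$-exact} if $\omega=\nabla v+zvA$
for some function $v$. The quotient of these two spaces is the first cohomology
group of $\Omega$ with coefficients in the flat line bundle whose holonomy along a
meridian is $e^{-z}$. When $e^z\ne1$, this group is nonzero if and only if
$\Delta_\gamma(e^z)=0$ \cite{Burde,deRham}. We recall that
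$\Delta_\gamma(1)=\pm1$.

\begin{lemma}[Compactly supported representatives]\label{lemmaCompact}
If $\Delta_\gamma(e^z)=0$, then some $z$-closed field with compact support in
$\Omega$ is not $z$-exact.
\end{lemma}

\begin{proof}
Take a $z$-closed field $\omega$ that is not $z$-exact. By tameness, $\gamma$ has
a bounded open neighborhood $N$ such that $N\setminus\gamma$ has the homotopy type
of a torus. The holonomy on this torus is nontrivial, so its twisted cohomology
vanishes. The exterior of a large ball is simply connected. Thus
$\omega=\nabla v+zvA$ on the union of these two sets. We multiply $v$ by a cutoff
function equal to $1$ near $\gamma$ and near infinity, and we subtract the
corresponding $z$-exact field from $\omega$.
\end{proof}

The next lemma shows that a class can be detected by the product $A\times\omega$
alone.

\begin{lemma}[Detection on a level surface]\label{lemmaDetection}
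Let $e^z\ne1$ and let $\omega_0,\omega_1,\dotsc$ be $z$-closed fields whose
differences are $z$-exact. If $A\times\omega_j\to0$ locally uniformly in $\Omega$,
then $\omega_0$ is $z$-exact.
\end{lemma}

\begin{proof}
Write $A=\nabla\theta$ with $\theta:\Omega\to\R/\Z$. After adding a constant, $0$
is a regular value, and $F=\theta^{-1}(0)$ is a two-sided surface, closed in
$\Omega$, along which $A$ is normal and nonzero. The circulation of a $z$-exact
field along a loop in $F$ vanishes, and the tangential part of $\omega_j$ tends to
$0$ locally uniformly on $F$. So $\omega_0$ has zero circulation along every loop
in $F$.

In a thin tubular neighborhood of $F$, take the real branch of $\theta$ that
vanishes on $F$. The field $e^{z\theta}\omega_0$ is curl-free with zero periods
there, so $\omega_0$ is $z$-exact there. Using a cutoff, we replace $\omega_0$ by a
field $\omega$ in the same class that vanishes near $F$.

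On $\Omega\setminus F$, take the branch $\theta\in(0,1)$. Then $e^{z\theta}\omega$
extends by zero to a curl-free field on $\Omega$. Every loop in $\Omega\setminus F$
has linking number zero and thus bounds in $\Omega$. Hence
$e^{z\theta}\omega=\nabla f$ on $\Omega\setminus F$, and $v=e^{-z\theta}f$ satisfies
$\nabla v+zvA=\omega$ on that set. Near a component $F_i$ of $F$, the function $f$
takes a constant value $f_i^+$ on the side where $\theta$ is close to $0$ and a
constant value $f_i^-$ on the other side. The function $v$ extends smoothly to
$\Omega$ if
\begin{equation}\label{eqMatching}
 f_i^+=e^{-z}f_i^-\qquad\text{for every }i.
\end{equation}

We are free to add a constant to $f$ on each component of $\Omega\setminus F$.
Let $G$ be the connected oriented graph whose vertices are these components and
whose edges are the $F_i$. The natural map $H_1(\Omega)\to H_1(G)$ is onto, and
the signed number of edges in the image of a loop is its linking number. So $G$
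has exactly one cycle, and the signed number of edges on it is $\pm1$. We solve
\eqref{eqMatching} along a spanning tree, which leaves one free constant. In the
one remaining equation, this constant has a coefficient $\pm e^{kz}(1-e^{z})\ne0$
with $k\in\Z$. Therefore \eqref{eqMatching} can be solved.
\end{proof}

\section{Inscribed polygons}\label{sectionPolygons}

From now until the end of \S\ref{sectionMainProof}, $\gamma$ is a $D$-quasicircle.
The letters $h$ and $H$ always denote integer powers of $2$. By scaling, we assume
that $\diam\gamma=h_0$, where $h_0<1$ is an absolute power of $2$ that will be
fixed in proposition~\ref{propositionLinking}.

\subsection{Subdivisions of the curve}
We choose finite sets $V_h\subset\gamma$ with $V_{2h}\subset V_h$, and we denote by
$\J_h$ the family of arcs into which $V_h$ cuts $\gamma$. For $h\ge h_0$, the set
$V_h$ consists of one fixed point. For $h<h_0$, we require that
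\[
 h/2\le\diam J\le h\qquad\text{for every }J\in\J_h.
\]
To achieve this, we cut from each arc of $\J_{2h}$ successive pieces of diameter
$h/2$ and we join the remainder to the last piece.

\begin{lemma}[Number of strands]\label{lemmaCount}
A ball of radius $\lambda h$ meets at most $CD^2$ arcs of $\J_h$.
\end{lemma}

\begin{proof}
We may assume that $h<h_0$. If $x$ and $y$ lie on two distinct arcs of $\J_h$ that
are not adjacent, both subarcs from $x$ to $y$ contain an arc of $\J_h$. By
\eqref{eqTurning}, $\abs{x-y}\ge h/(2D)$. The open neighborhoods of radius $h/(4D)$
of the arcs thus cover no point more than three times. Each of them has volume at
least $ch^3/D^2$, and the conclusion follows by comparing volumes.
\end{proof}

If $I$ is an oriented subarc from $x$ to $y$, let $P_h(I)$ be the polygonal path
through $x$, the successive points of $V_h$ on $I$, and $y$. Let $P_h$ be the closed
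polygon with vertices $V_h$. The sides of all these polygons have length at
most $h$.

\subsection{Smoothing and local potentials}
We use the following form of the Poincar\'e lemma.

\begin{lemma}[Local potentials]\label{lemmaLocal}
Let $B\subset\R^3$ be an open ball of radius $r$. A function $g$ with compact
support in $B$ and zero integral is the divergence of a field with compact support
in $B$ and bounded by $Cr\sup\abs g$. A divergence-free field $b$ with compact
support in $B$ is the curl of a field with compact support in $B$ and bounded by
$Cr\sup\abs b$.
\end{lemma}

Both fields are given by the linear Bogovski\u{\i} operators
\cite{CostabelMcIntosh}. These operators preserve smoothness and compact support in
$B$, and their kernels are bounded by $C\abs{x-y}^{-2}$.

Let $\rho_h$ be a standard mollifier supported in the ball $B(0,h)$, and write
$\rho_h^x=\rho_h(\cdot-x)$. We regard an oriented segment $[x,y]$ as a vector
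measure. For a linear combination $T$ of segments, we put $\mol T_h=\rho_h*T$.
Then
\[
 \dive\mol{[x,y]}_h=\rho_h^x-\rho_h^y,\qquad
 \abs{\mol{[x,y]}_h}\le C\abs{x-y}h^{-3}.
\]
By lemma~\ref{lemmaLocal}, there is a real field $R_h$ supported in $B(0,2h)$ with
$\dive R_h=\rho_h-\rho_{2h}$ and $\abs{R_h}\le Ch^{-2}$. We write
$R_h^x=R_h(\cdot-x)$.

Let $Q$ be a polygonal path from $x$ to $y$ with $n$ sides and diameter at most
$\lambda h$. The field on the right-hand side below is divergence-free. By
lemma~\ref{lemmaLocal}, there is a real field $A_h(Q)$ supported in $B(x,Ch)$ such
that
\begin{equation}\label{eqElementary}
 \curl A_h(Q)=\mol Q_h-\mol{[x,y]}_{2h}-R_h^x+R_h^y,
 \qquad \abs{A_h(Q)}\le Cn/h.
\end{equation}
For $J\in\J_{2h}$ we put $A_{h,J}=A_h(P_h(J))$; this field is zero when $h\ge h_0$.
By lemma~\ref{lemmaCount},
\begin{equation}\label{eqSumAJ}
 \sum_{J\in\J_{2h}}\abs{A_{h,J}}\le\frac{CD^2}{h}\,\mathbf 1_{\{d\le Ch\}}.
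\end{equation}

\subsection{Linking fields of the curve and of its subarcs}

\begin{proposition}[Linking field]\label{propositionLinking}
If the absolute constant $h_0$ is small enough, then
\[
 A=\sum_{h<h_0}\ \sum_{J\in\J_{2h}}A_{h,J}
\]
is a linking field, it vanishes where $d\ge1$, and $\abs A\le CD^2/d$.
\end{proposition}

\begin{proof}
By \eqref{eqSumAJ}, the sum is locally finite in $\Omega$, satisfies the bound and
vanishes where $d>Ch_0$. We fix $h_0$ so that $Ch_0<1$. When \eqref{eqElementary}
is summed over $J\in\J_{2h}$, the terms containing $R_h$ cancel, and we obtain
$\mol{P_h}_h-\mol{P_{2h}}_{2h}$. The sum over the scales $H\ge h$ is thus a field on
$\R^3$ whose curl is $\mol{P_h}_h$. Given a loop in $\Omega$ and $h$ small enough,
this partial sum equals $A$ along the loop. By Stokes' theorem, its circulation is
the linking number with $P_h$, which is the linking number with $\gamma$.
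\end{proof}

The same construction applies to a subarc closed up by a short chord.

\begin{lemma}[Subarcs closed by a chord]\label{lemmaChord}
Let $x,y\in V_h$ with $\abs{x-y}\le\lambda h$, and let $I$ be a subarc from $x$ to
$y$ that satisfies \eqref{eqTurning}. There is a field $A^h_{xy}$ supported in
$B(x,CDh)$ such that
\[
 \curl A^h_{xy}=\mol{P_h(I)-[x,y]}_h,\qquad
 \abs{A^h_{xy}}\le\frac{CD^2}{h+d}.
\]
\end{lemma}

\begin{proof}
For $H\ge h$, consider the closed polygon $L_H=P_H(I)+[y,x]$. Each side of $L_{2H}$
is replaced in $L_H$ by a polygonal path of diameter at most $CH$; the chord is
replaced by itself. We sum \eqref{eqElementary} over these paths and we use
lemma~\ref{lemmaCount}. This shows that $\mol{L_H}_H-\mol{L_{2H}}_{2H}$ is the curl
of a field bounded by $CD^2/H$ and supported within distance $CH$ of $I$.

We stop at the first scale $H\ge\lambda Dh$. At this scale, $\mol{L_H}_H$ is
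divergence-free, supported in $B(x,CH)$ and bounded by $CD^2/H^2$, so it is itself
the curl of such a field. The sum of all these fields is bounded by
$\sum_{H\ge\max(h,d/C)}CD^2/H$.
\end{proof}

\section{Potentials of divergence-free fields}\label{sectionPotential}

A divergence-free field on $\Omega$ can be pictured as a current that leaves the
curve at some points and returns to it at others. We first replace it, at each
scale, by currents along short chords. We then close each chord by a subarc.

\subsection{Deformation onto chords}
For $h\le1$ we choose a maximal $h$-separated subset $E_h$ of $V_h$, in such a way
that $E_{2h}\subset E_h$. Every point of $\gamma$ is within distance $2h$ of $E_h$,
and
\begin{equation}\label{eqNet}
 \#\bigl(E_h\cap B(\xi,th)\bigr)\le Ct^3\qquad\text{for }\xi\in\R^3,\ t\ge1.
\end{equation}
Given $\lambda$, there are functions $\varphi_x$, $x\in E_h$, supported in
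$B(x,Ch)$, with $0\le\varphi_x\le1$ and $\abs{\nabla\varphi_x}\le C/h$, whose sum is
$1$ near $\{d\le\lambda h\}$.

The following lemma is a smooth version of the deformation theorem of Federer and
Fleming \cite{FedererFleming}.

\begin{lemma}[Deformation onto chords]\label{lemmaDeformation}
Let $b$ be a field on $\R^3$ supported in $\{d\le\lambda h\}$, and assume that
\[
 \abs b\le\frac M{h^2},\qquad \dive b=\sum_{x\in E_h}p_x\rho_h^x,\qquad\abs{p_x}\le M.
\]
Then
\[
 b=\curl a+\sum_{x,y}c_{xy}\mol{[x,y]}_h,\qquad
 \sum_{x,y}c_{xy}(\delta_x-\delta_y)=\sum_xp_x\delta_x,
\]
where the sums run over the pairs of distinct points of $E_h$ with
$\abs{x-y}\le Ch$, where $\abs{c_{xy}}\le CM$, and where the field $a$ is supported
in $\{d\le Ch\}$ and bounded by $CM/h$.
\end{lemma}

\begin{proof}
Define
\[
 g_{xy}=(\varphi_y\nabla\varphi_x-\varphi_x\nabla\varphi_y)\cdot b
 +p_y\varphi_x\rho_h^y-p_x\varphi_y\rho_h^x,\qquad w_{xy}=\int g_{xy}.
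\]
These quantities are antisymmetric in $x,y$ and vanish unless $\abs{x-y}\le Ch$.
Moreover, $\abs{g_{xy}}\le CM/h^3$ and $\abs{w_{xy}}\le CM$. We have
\[
 \dive(\varphi_xb)=p_x\rho_h^x+\sum_yg_{xy},
\]
and by integration $\sum_yw_{xy}=-p_x$. Lemma~\ref{lemmaLocal} gives fields
$\tau_{xy}=-\tau_{yx}$, supported in $B(x,Ch)$ and bounded by $CM/h^2$, such that
$\dive\tau_{xy}=g_{xy}-\frac12w_{xy}(\rho_h^x+\rho_h^y)$. The field
\[
 \varphi_xb-\sum_y\tau_{xy}+\frac12\sum_yw_{xy}\mol{[x,y]}_h
\]
has divergence $(p_x+\sum_yw_{xy})\rho_h^x=0$. It is thus the curl of a field
supported in $B(x,Ch)$ and bounded by $CM/h$. We sum over $x$. The fields
$\tau_{xy}$ cancel, and the conclusion holds with $c_{xy}=-w_{xy}/2$.
\end{proof}

\subsection{Closing the chords along the curve}

\begin{proposition}[Potentials modulo the linking field]\label{propositionPotential}
Let $A$ be the field of proposition~\ref{propositionLinking}. Let $\beta$ be a
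divergence-free field on $\Omega$ that vanishes where $d\ge1$ and satisfies
$\abs\beta\le d^{-3/2}$. Then there are a function $f$ and a field $\zeta$ on
$\Omega$ such that
\[
 \beta=\curl(\zeta-fA),\qquad\abs\zeta\le CD^5d^{-1/2}.
\]
\end{proposition}

The field $\beta$ need not be integrable, since the dimension of $\gamma$ may exceed
$3/2$. This is why we do not use the Biot--Savart law. The function $f$ will be the
intensity of the current that returns along $\gamma$.

\begin{proof}[Proof of proposition~\ref{propositionPotential}]
All the scales in this proof are at most $1$.

\step{Step 1. Truncation.}
Let $\psi_h$ be a cutoff function that vanishes where $d\le h$, equals $1$ where
$d\ge2h$ and satisfies $\abs{\nabla\psi_h}\le C/h$. The function
$\dive(\psi_h\beta)=\nabla\psi_h\cdot\beta$ is bounded by $Ch^{-5/2}$. With a
partition of unity as above, we set
\[
 q^h_x=\int\varphi_x\nabla\psi_h\cdot\beta\quad\text{for }x\in E_h,
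 \qquad\text{so that }\abs{q^h_x}\le Ch^{1/2},
\]
and $q^h_x=0$ for $x\notin E_h$. We apply lemma~\ref{lemmaLocal} to each function
$\varphi_x\nabla\psi_h\cdot\beta-q^h_x\rho_h^x$ and we subtract the resulting fields
from $\psi_h\beta$. This gives a field $\beta_h$ on $\R^3$ with
\[
 \dive\beta_h=\sum_xq^h_x\rho_h^x,\qquad\abs{\beta_h}\le Ch^{-3/2},\qquad
 \beta_h=\beta\ \text{ where }d>Ch.
\]
As $\psi_1\beta=0$, we have $\beta_1=0$ and $q^1=0$.

For $h\le1/2$, the field
\[
 b_h=\beta_h-\beta_{2h}-\sum_xq_x^{2h}R_h^x
\]
is supported in $\{d\le Ch\}$, is bounded by $Ch^{-3/2}$ and has divergence
$\sum_x(q^h_x-q^{2h}_x)\rho_h^x$. By lemma~\ref{lemmaDeformation},
\begin{equation}\label{eqbh}
 b_h=\curl a_h+\sum_{x,y}c^h_{xy}\mol{[x,y]}_h,
\end{equation}
with $\abs{c^h_{xy}}\le Ch^{1/2}$ and
$\abs{a_h}\le Ch^{-1/2}\mathbf 1_{\{d\le Ch\}}$.

\step{Step 2. The return current.}
For each pair in \eqref{eqbh}, let $I_{xy}$ be a subarc from $x$ to $y$ that
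satisfies \eqref{eqTurning}. Let $\varepsilon_{xy}=1$ if it follows the orientation
of $\gamma$, and $\varepsilon_{xy}=-1$ otherwise. We define step functions on
$\gamma$, taken to be continuous from the right, by
\[
 u_h=\sum_{x,y}c^h_{xy}\varepsilon_{xy}\mathbf 1_{I_{xy}},\qquad
 U_h=\sum_{h\le H\le1/2}u_H,\qquad U_1=0.
\]
They are constant on the arcs of $\J_h$. If $s\in I_{xy}$, then $\abs{s-x}\le CDh$.
By \eqref{eqNet}, this happens for at most $CD^3$ pairs, so that
$\abs{u_h}\le CD^3h^{1/2}$. Hence $U_h$ converges uniformly as $h\to0$ to a function
$U$, and
\begin{equation}\label{eqUh}
 \abs{U-U_h}\le CD^3h^{1/2}.
\end{equation}

By the second identity of lemma~\ref{lemmaDeformation}, the jump of $u_h$ at $x$ is
$q^h_x-q^{2h}_x$. The jumps telescope: $U_h$ jumps only at the points $x\in E_h$, by
$q^h_x$. Let $s,s'\in\gamma$ with $h/2<\abs{s-s'}\le h$. These points are joined by
a subarc of diameter at most $Dh$, which contains at most $CD^3$ points of $E_h$.
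Together with \eqref{eqUh}, this gives
\[
 \abs{U(s)-U(s')}\le CD^3\abs{s-s'}^{1/2}.
\]
Let $f$ be a Whitney extension of $U$ to $\R^3$. It is smooth in $\Omega$ and
satisfies the same H\"older estimate with another constant $C$. In view of
\eqref{eqUh}, for every $J\in\J_{2h}$,
\begin{equation}\label{eqColor}
 \abs{U_{2h}(J)-f}\le CD^3h^{1/2}\qquad\text{on the support of }A_{h,J}.
\end{equation}

\step{Step 3. Summation over the scales.}
If $u$ is constant on the arcs of $\J_h$, let $uP_h$ be the polygon $P_h$ with each
side weighted by the value of $u$ on the corresponding arc. By the definition of
$u_h$, we have $u_hP_h=\sum c^h_{xy}P_h(I_{xy})$. Thus \eqref{eqbh} and
lemma~\ref{lemmaChord} give
\begin{equation}\label{eqFirst}
 b_h-\mol{u_hP_h}_h=\curl\Bigl(a_h-\sum_{x,y}c^h_{xy}A^h_{xy}\Bigr).
\end{equation}
Since the jumps of $U_{2h}$ are the numbers $q^{2h}_x$, \eqref{eqElementary} gives
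\begin{equation}\label{eqSecond}
 \mol{U_{2h}P_h}_h-\mol{U_{2h}P_{2h}}_{2h}-\sum_xq^{2h}_xR_h^x
 =\curl\sum_{J\in\J_{2h}}U_{2h}(J)A_{h,J}.
\end{equation}
Put $B_h=\beta_h-\mol{U_hP_h}_h$. The left-hand side of \eqref{eqFirst} minus that of
\eqref{eqSecond} is $B_h-B_{2h}$. Moreover $B_1=0$, and $B_h=\beta$ where $d>Ch$.
We sum over $h\le1/2$ and obtain $\beta=\curl(\zeta-fA)$ in $\Omega$, with
\[
 \zeta=\sum_ha_h-\sum_h\sum_{x,y}c^h_{xy}A^h_{xy}
 -\sum_h\sum_{J\in\J_{2h}}\bigl(U_{2h}(J)-f\bigr)A_{h,J}.
\]
The terms of scale $h$ vanish where $d>CDh$, so the sums are locally finite in
$\Omega$.

At a given point and a given scale, at most $CD^3$ of the fields $A^h_{xy}$ are
nonzero, by \eqref{eqNet}. By lemma~\ref{lemmaChord}, \eqref{eqSumAJ} and
\eqref{eqColor}, we conclude that
\[
 \abs\zeta\le C\sum_{h\ge d/C}h^{-1/2}
 +C\sum_hD^3h^{1/2}\frac{D^2}{h+d}
 +C\sum_{h\ge d/C}D^3h^{1/2}\frac{D^2}h\le\frac{CD^5}{d^{1/2}}.\qedhere
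\]
\end{proof}

\section{The zero-free disc}\label{sectionMainProof}

\begin{proof}[Proof of theorem~\ref{theoremMain}]
Let $A$ be given by proposition~\ref{propositionLinking}, and let
$\Delta_\gamma(e^z)=0$. In particular $e^z\ne1$. For a field $\omega$ on $\Omega$,
we set
\[
 N(\omega)=\sup_\Omega d^{3/2}\abs{A\times\omega}.
\]

\step{Step 1. Improving a representative.}
Let $\omega$ be $z$-closed with $N(\omega)<\infty$. The field
$A\times\omega=-z^{-1}\curl\omega$ is divergence-free and vanishes where $d\ge1$.
By proposition~\ref{propositionPotential},
\[
 A\times\omega=\curl(\zeta-fA),\qquad\abs\zeta\le CD^5N(\omega)\,d^{-1/2}.
\]
The field $\omega+z(\zeta-fA)$ is curl-free, so it equals $\kappa A+\nabla v$ for
some $\kappa\in\C$ and some function $v$. The field
\[
 \omega'=\omega-(\nabla v+zvA)=(\kappa+zf-zv)A-z\zeta
\]
lies in the class of $\omega$, and $A\times\omega'=-zA\times\zeta$. Since
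$\abs A\le CD^2/d$, there is an absolute constant $C_1$ such that
\begin{equation}\label{eqContraction}
 N(\omega')\le C_1\abs zD^7N(\omega).
\end{equation}

\step{Step 2. Iteration.}
Let $\omega_0$ be given by lemma~\ref{lemmaCompact}. Its support is compact, so
$N(\omega_0)<\infty$. We define $\omega_{j+1}=\omega_j'$. If $C_1\abs zD^7<1$, then
$N(\omega_j)\to0$ by \eqref{eqContraction}, and $\omega_0$ is $z$-exact by
lemma~\ref{lemmaDetection}. This is a contradiction, and therefore
$\abs z\ge C_1^{-1}D^{-7}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{theoremTorus}]
The Alexander polynomial of $T_{p,q}$ is
\[
 \frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)},
\]
and it has a simple zero at $t_0=e^{2\pi i/(pq)}$. This zero persists under
connected sums, because the polynomial is multiplicative. The product of the
Alexander polynomials of two concordant knots has the form $\pm t^kg(t)g(t^{-1})$
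with $g\in\Z[t]$ \cite{FoxMilnor}, so it vanishes to even order at $t_0$. Hence
$t_0$ is also a zero for every knot concordant to $T_{p,q}$. We apply
theorem~\ref{theoremMain} with $z=2\pi i/(pq)$.
\end{proof}

\begin{remark}
If a tame $D$-quasicircle has genus $g$, its normalized Alexander polynomial is a
product of at most $g$ factors $1-w/w_i$ in the variable $w=t-2+t^{-1}$. By
theorem~\ref{theoremMain}, $\abs{w_i}\ge cD^{-14}$. So only finitely many Alexander
polynomials occur for given $D$ and $g$, and the determinant of the knot is at most
$(CD^{14})^g$. The crossing number of an alternating knot does not exceed its
determinant \cite{Crowell}. Thus $D$-quasicircles represent only finitely many
alternating knots of each genus.
\end{remark}

\section{Optimality of the exponent}\label{sectionSharp}

We first show that a large linking number, repeated many times, produces a zero
close to $1$. We use the extension of the Burau representation to string links
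\cite{LinTianWang}, in the language of colorings. Let $\sigma$ denote the generator
of the braid group on two strands.

\begin{lemma}[Zeros from linking]\label{lemmaZeros}
There exists $C>0$ with the following property. Let $L$ be a string link with two
strands and linking number $\ell$. Let $m\ge3$, let $j$ be odd, and assume that
$\abs j\le m\abs\ell$ and $m\abs\ell>C$. Then the Alexander polynomial of the closure
of $L^m\sigma^j$ has a zero $e^z$ with $\abs z\le C/(m\abs\ell)$.
\end{lemma}

\begin{proof}
A $t$-coloring of a diagram assigns a complex number to each arc, so that at a
crossing of sign $\varepsilon$,
\[
 c_{\mathrm{out}}-c_{\mathrm{in}}=(t^\varepsilon-1)(c_{\mathrm{in}}-c_{\mathrm{over}}).
\]
These are the Wirtinger relations for the affine maps $\xi\mapsto t\xi+(1-t)c$. For
$t\ne0,1$, a knot has a nonconstant coloring if and only if $\Delta(t)=0$.

At $t=1$, the two bottom colors $a,b$ of $L$ extend in exactly one way to a coloring.
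The same is thus true over the field of rational functions of $t$, and the colors are
regular at $1$. Constants are colorings, so the difference of the top colors is
$\mu(t)(a-b)$ for a rational function $\mu$. To first order at $t=1$, the color of
the first strand changes by $\ell(t-1)(a-b)$ and that of the second one by the
opposite amount. Hence $\mu(1)=1$ and $\mu'(1)=2\ell$. The braid $\sigma$ multiplies
the difference of the colors by $-t$. Both $L$ and $\sigma$ preserve $a+tb$, which
corresponds to the product of the two meridians.

Assume that $t_0\ne0,\pm1$ and $\mu(t_0)^m(-t_0)^j=1$. Take the rational coloring of
$L^m\sigma^j$ with bottom colors $(0,1)$, and multiply it by the power of $t-t_0$
that makes it finite and nonzero at $t_0$. At $t_0$, both $a-b$ and $a+t_0b$ agree
at the top and at the bottom. We get a coloring of the closure, which is nonconstant
because one of its colors is $0$. So $\Delta(t_0)=0$.

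The meromorphic function $F(z)=\mu(e^z)e^{jz/m}$ satisfies $F(0)=1$ and
$\abs{F'(0)}=\abs{2\ell+j/m}\ge\abs\ell$. Assume that $F^m\ne-1$ in the disc
$\abs z<r$. Then $m(F-1)$ vanishes at $0$ and omits the three values
$m(e^{ki\pi/m}-1)$, $k\in\{-1,1,3\}$. Uniformly in $m\ge3$, these values are
bounded, separated from each other and separated from $0$. The Schwarz--Pick lemma
for the sphere with three punctures gives $m\abs{F'(0)}\le C/r$. Thus $F(z)^m=-1$
for some $z$ with $0<\abs z\le C/(m\abs\ell)<1$, and we take $t_0=e^z$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{theoremSharp}]
Let $k$ be a large even integer and $n=k(k+2)$.

\step{Step 1. A coil.}
Let $p:[0,n]\to[0,1]^2$ be the path of speed $1/k$ from $(0,0)$ to $(1,1)$ that runs
back and forth along the $k+1$ rows $[0,1]\times\{i/k\}$. Consider the arc
\[
 s\longmapsto\bigl(s\bmod1,\,p(s)\bigr)\in(\R/\Z)\times[0,1]^2.
\]
It winds $n$ times around the solid torus. If $\abs{s-s'}\ge1/2$, the corresponding
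points are at distance at least $c/k$. If $\abs{s-s'}\le1/2$, their distance and the
diameter of the subarc between them are both comparable to $\abs{s-s'}$. So the arc
satisfies \eqref{eqTurning} with constant $Ck$.

\step{Step 2. A cell.}
In a cylinder of unit size, we fix two disjoint solid tori whose cores form a Hopf
link, and we put a coil in each of them. We join the ends of the coils to the bottom
and to the top of the cylinder by four fixed disjoint arcs that leave the solid tori
transversally. This gives a string link $L$ whose strands satisfy \eqref{eqTurning}
with constant $Ck$ and lie at distance at least $c$ from each other. Its linking
number is $\ell=\pm n^2+O(n)$, so $\abs\ell\ge ck^4$.

\step{Step 3. A chain of cells.}
Take an unknotted closed lattice polygon that fills a cube of side $k$ layer by layer
and closes up outside the cube. A tube around it is a chain of $m+1$ cylinders,
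uniformly bi-Lipschitz to the one above, with $ck^3\le m\le Ck^3$, and cylinders that
are not adjacent are at distance at least $c$. We insert $L$ in $m$ of them and one
crossing in the last one. This gives a knot $\gamma$ of diameter at most $Ck$. Two
points of $\gamma$ at distance less than a small constant lie on the same strand, in
the same cylinder or in adjacent ones. Hence $\gamma$ is a $Ck$-quasicircle.

This knot is the closure of $L^m\sigma^j$, where the odd number $j$ accounts for the
framing of the tube. Two parallel longitudes of the tube have length at most $Cm$ and
distance at least $c$, so the Gauss integral gives $\abs j\le Cm^2$. For large $k$,
this is less than $m\abs\ell$. Lemma~\ref{lemmaZeros} provides a zero $e^z$ with
$\abs z\le Ck^{-7}$, and it remains to choose $k$ comparable to $D$.
\end{proof}

\section{Quasicircles with large distortion}\label{sectionDistortion}

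The \emph{wrapping number} of a smooth or polygonal knot in a solid torus is the
least number of points in which it meets a meridian disc transversally. It is
multiplicative under iterated satellite constructions \cite{Schubert}. The following
lemma is proved by Pardon's argument \cite{Pardon}, applied to a torus that surrounds
the curve instead of containing it.

\begin{lemma}[Wrapping number and distortion]\label{lemmaWrapping}
A smooth knot with wrapping number $w$ in a knotted solid torus has distortion at
least $cw$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the knot, $\delta$ its distortion and $F$ the boundary of the solid
torus, which we take smooth. We say that an open set \emph{carries} $F$ if it
contains two closed curves on $F$ with odd intersection number. Two disjoint open
sets cannot both carry $F$.

Let $S$ be a sphere transverse to $F$ that meets $\gamma$ transversally in fewer than
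$w$ points. Then every curve of $S\cap F$ bounds a disc in $F$. Otherwise, we take an
essential curve that is innermost on $S$ and we remove the inessential curves inside
it by surgery along $F$. This gives a compressing disc for $F$ that meets $\gamma$ in
fewer than $w$ points. As the solid torus is knotted, it is a meridian disc, which is
impossible. It follows that exactly one side of $S$ carries $F$.

Call \emph{box of size $r$} an open rectangular box with sides $r$, $2^{1/3}r$ and
$2^{2/3}r$. Its two halves across the longest side have size $2^{-1/3}r$. Let
$r_*>0$ be the infimum of the sizes of the boxes that carry $F$. The length of
$\gamma$ in a box of size $2r_*$ is at most $C\delta r_*$. By the coarea formula, we
find a box $B$ of size at most $1.2\,r_*$ that carries $F$, and a rectangle that cuts
$B$ into two parts, each contained in a box of size less than $r_*$, such that
$\partial B$ and the rectangle meet $\gamma$ transversally in at most $C\delta$
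points.

We remove from $B$ a thin slab along the rectangle, except over a window that shrinks
from the whole rectangle to a small disc away from $F$ and $\gamma$. After rounding
the corners and perturbing, this gives a smooth family of balls $B_t$, $t\in[0,1]$,
whose boundaries meet $\gamma$ in at most $C\delta$ points. Except for finitely many
$t$, these boundaries are transverse to $\gamma$ and to $F$. At each exceptional
value there is a single nondegenerate tangency.

Assume that $C\delta<w$. For ordinary $t$, one side of $\partial B_t$ carries $F$.
At an exceptional value, $F\cap\partial B_t$ has a planar neighborhood in $F$ whose
boundary curves come from nearby ordinary values and thus bound discs. So one side
carries $F$ again. Carrying $F$ is an open condition in $t$, and $B_0$ carries $F$;
hence so does $B_1$. The last window misses $F$, so one of the two parts of $B$
carries $F$. This contradicts the definition of $r_*$.
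\end{proof}

\begin{proof}[Proof of theorem~\ref{theoremDistortion}]
Every homotopy class of loops in a solid torus contains a knot with hyperbolic
exterior \cite{Myers}. Fix such a polygonal knot $\kappa$ in $(\R/\Z)\times[0,1]^2$
with winding number one. Its lift $\kappa_m$ to $(\R/m\Z)\times[0,1]^2$ is a knot
with hyperbolic exterior. A meridian disc meeting $\kappa_m$ once would give an
essential annulus in that exterior, so the wrapping number of $\kappa_m$ is at
least $2$.

\step{Step 1. Construction.}
Let $\gamma_0$ be a knotted polygon in the unit lattice, and let $r_j=N^{-j}$.
Assume that $\gamma_j$ is a polygon with $m$ edges in the lattice of step $r_j$. We
parametrize its neighborhood of radius $r_j/20$ for the maximum norm by
$(\R/m\Z)\times[0,1]^2$, edge by edge, with a finite list of piecewise linear models
up to similarity. The image of $\kappa_m$ is then made of finitely many types of
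tangles, and the list does not depend on $j$. If $N$ is a large enough integer, a
small isotopy inside the tube thus moves this image to a polygon $\gamma_{j+1}$ in
the lattice of step $r_{j+1}$.

The wrapping number of $\gamma_j$ in the tube around $\gamma_0$ is at least $2^j$.
Lemma~\ref{lemmaWrapping} gives the bound on the distortion.

\step{Step 2. Bounded turning.}
The projection of the tube onto its core maps $\gamma_{j+1}$ to $\gamma_j$ and moves
points by at most $r_j/10$. In the infinite cyclic cover of the tube, $\kappa$ lifts
to a single periodic line. Therefore, if the projections of $x,y\in\gamma_{j+1}$ are
joined by a path in $\gamma_j$, then $x$ and $y$ are joined in $\gamma_{j+1}$ within
distance $Cr_j$ of that path.

Let $x,y\in\gamma_i$. If $\abs{x-y}\ge1/2$, then \eqref{eqTurning} holds because the
diameters of the curves are bounded. Otherwise, let $j\le i$ be the largest index
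with $\abs{x-y}<r_j/2$. The iterated projections of $x$ and $y$ on $\gamma_j$ are at
distance less than $r_j$, so they lie on the same edge or on consecutive edges. If
$j=i$, this gives \eqref{eqTurning} directly. If $j<i$, then $x$ and $y$ are joined
by a subarc of diameter at most $C(r_j+r_{j+1}+\dotsb)\le CN\abs{x-y}$. The constant
does not depend on $i$.
\end{proof}

\end{document}
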